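\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\title{On instanton bundles over twistor spaces of positive type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study instantons on an arbitrary compact, simply connected, half conformally flat four-manifold of positive scalar curvature. Its twistor space need not be algebraic or contain a divisor. In the first section we extend the ADHM theorem to this setting: every unitary instanton bundle is the cohomology of a unique monad whose middle term is an instanton of minimal charge. In the second section we show that all moduli spaces of instantons of rank two are connected, that the framed moduli spaces are almost complex in every rank, and that those of rank two and minimal charge have the integral cohomology ring of a product of projective lines.
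\end{abstract}

\section*{Introduction}

Let $M$ be a compact, simply connected, half conformally flat Riemannian four-manifold with scalar curvature $s>0$. We orient $M$ so that $W^+=0$ and write $\pi:P\to M$ for its twistor fibration \cite{AHS}. An \emph{instanton} is a Hermitian vector bundle on $M$ with a unitary connection satisfying $F^+=0$. Its pullback to $P$ is a holomorphic bundle, the associated instanton bundle. We have $b_+(M)=0$, so by Donaldson's theorem $H^2(M,\ZZ)$ has a basis $e_1,\dots,e_n$ with $e_ie_j=-\delta_{ij}$.

For $n=0$ the instanton bundles are given by the monads of Atiyah, Drinfeld, Hitchin and Manin \cite{ADHM}, and Taubes \cite{T2} proved that the moduli spaces of rank two are connected. Monads for $n=1$ were found by Donaldson \cite{D2} and Buchdahl \cite{B1}.

For larger $n$ the theory has rested on a surface $S\subset P$ of degree one containing a twistor fibre. Extending \cite{D1}, Buchdahl \cite{B2} identified framed instantons with framed holomorphic bundles on the blown-up plane $S$, and Matuschke \cite{Ma} proved that this is a real-analytic isomorphism of moduli spaces. Monads \cite{B3} and topological information \cite{Sa} can then be obtained by algebraic geometry on $S$. However, the Riemann--Roch theorem produces such a surface only for $n\le3$, and for $n\ge5$ the space $P$ may have no nonconstant meromorphic function \cite{DF}. Here we make no assumption on divisors in $P$.

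In the first section we prove the ADHM theorem for all $M$ and all ranks (Theorem \ref{adhm}). The charge $k$ of an instanton is the dimension of a space of harmonic spinors, and we call the instanton \emph{minimal} if $k=0$. Minimal instantons have compact moduli spaces. There are fixed line bundles $\mathcal U,\mathcal L$ on $P$ such that every instanton bundle of charge $k$ is the cohomology of a unique unitary monad
\[
\mathcal U^{\oplus k}\longrightarrow\pi^*B\longrightarrow\mathcal L^{\oplus k}
\]
with $B$ minimal. We construct $B$ from the Green's operator of the conformal Laplacian. The equation used for this is the curved form of an identity of Osborn \cite{Os}, on which the reciprocity of Corrigan and Goddard \cite{CG} on $\RR^4$ is based. It contains the 't~Hooft ansatz as a special case.

In the second section we show that the moduli space of instantons of rank two with given Chern classes is connected whenever it is nonempty, and that it is nonempty exactly when $k\ge0$ after normalizing $c_1$ (Theorem \ref{conn}). No lower bound on the charge is needed. Compact components are excluded by a real version of Mukai's argument for sheaves on K3 surfaces \cite{Mu}. We then use connectedness to construct an almost complex structure on the framed moduli spaces of all ranks (Corollary \ref{ac}). Finally we compute the integral cohomology ring in rank two and minimal charge (Theorem \ref{ring}), by the diagonal method of Ellingsrud and Str{\o}mme \cite{ES}.

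Two questions remain open. We do not prove connectedness in rank at least three, and for general $M$ we have no explicit formulas for the minimal instantons.

We use without further comment the Weitzenb\"ock formulas, the index theorem, and Uhlenbeck's theorems on compactness and removable singularities, as presented in \cite{AHS} and \cite{DK}.

\section{Monads for instanton bundles}

\subsection{The charge of an instanton}

Every line bundle on $M$ carries an instanton connection, unique up to gauge. Let $\ell_i$ be the one with $c_1=e_i$, and put $\ell=\bigotimes\ell_i$ and $e=\sum e_i$. Let $\Sigma^\pm$ be the spin$^c$ bundles with determinant $\ell$. Locally $\Sigma^\pm=S^\pm\otimes\ell^{1/2}$, where $S^\pm$ are the spinor bundles.

Clifford multiplication by an oriented orthonormal frame gives unitary maps $\gamma_a:\Sigma^+\to\Sigma^-$, which may be identified with the quaternions $1,i,j,k$. Summing over repeated indices, we have
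\begin{equation}\label{cliff}
\gamma_a^*\gamma_b+\gamma_b^*\gamma_a=2\delta_{ab},\qquad
\gamma_a\gamma_b^*\gamma_a=-2\gamma_b,\qquad
\gamma_a^*X\gamma_a=2\tr X
\end{equation}
for $X\in\End\Sigma^-$. For a Hermitian bundle $E$ with unitary connection, the Dirac operators on $\Hom(\Sigma^\pm,E)$ are
\[
D^+\omega=(\nabla_a\omega)\gamma_a^*,\qquad D^-\psi=-(\nabla_a\psi)\gamma_a .
\]
Since $\ell$ is an instanton, the Lichnerowicz formula reads
\begin{equation}\label{lich}
D^-D^+\omega=\nabla^*\nabla\omega+\tfrac s4\,\omega+F^+_E\cdot\omega .
\end{equation}
Thus $D^+$ is injective if $E$ is an instanton. By the index theorem, $K(E)=\ker D^-$ then has dimension
\begin{equation}\label{charge}
k(E)=c_2(E)-\tfrac12c_1(E)\bigl(c_1(E)-e\bigr).
\end{equation}
We call this number the \emph{charge}, and $E$ \emph{minimal} if $k(E)=0$. Formula (\ref{charge}) defines an additive function on all complex vector bundles. From $4c_2(\Sigma^+)=e^2-2\chi(M)-3\,\mathrm{sign}(M)=-4$ we get
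\begin{equation}\label{ksigma}
k(\Sigma^+)=-1 .
\end{equation}
If $E$ has rank $r$ and $c_1(E)=\sum a_ie_i$, then
\begin{equation}\label{twist}
k(E\otimes\ell_i)=k(E)+a_i,\qquad k(E\otimes\ell_i^{-1})=k(E)+r-a_i .
\end{equation}

Fix a point $p\in M$. A \emph{real instanton} is a Euclidean bundle $\V$ with an orthogonal connection satisfying $F^+=0$. On $\Omega^+(\V)$ we then have $2d^+d^*=\nabla^*\nabla+s/3$, so $d^+$ is surjective. Put
\[
H^1_p(\V)=\ker d^+\big/\{d\phi:\phi\in\Omega^0(\V),\ \phi(p)=0\}.
\]
As $d$ is injective on sections vanishing at $p$, these spaces form a vector bundle when $\V$ varies in a family. The index theorem gives
\begin{equation}\label{dim}
\dim_\RR H^1_p(\V)=-2p_1(\V)=2k(\V\otimes\CC).
\end{equation}

Let $\M(r,c,k)$ be the moduli space of instantons of rank $r$, first Chern class $c=\sum a_ie_i$ and charge $k$, with a unitary frame at $p$.

\begin{lemma}\label{basic}
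The space $\M(r,c,k)$ is a manifold of real dimension
$4rk+2\sum a_i(r-a_i)$, with tangent spaces $H^1_p(\mathfrak u(E))$. It is empty for $k<0$. The space $\M(r,c,0)$ is compact, and it is nonempty exactly when $0\le a_i\le r$ for all $i$.
\end{lemma}

{\it Proof:} The based gauge group acts freely and $d^+$ is surjective. With (\ref{dim}) this gives the first statement. The second holds because $k=\dim K(E)$. Bubbling preserves $c_1$ and lowers $c_2$, so it cannot occur for $k=0$. The inequalities are necessary by (\ref{twist}). If they hold, there is a sum of $r$ line bundles with first Chern class $c$, each a product of distinct $\ell_i$, and this sum is minimal. $\Box$

\subsection{Twistor spinors and harmonic spinors}

This subsection is local, and all bundles live on an open subset of $M$. Let $B$ be a Hermitian bundle with unitary connection. A homomorphism $\omega:\CC^k\otimes\Sigma^+\to B$ is a \emph{twistor spinor} if
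\[
\nabla_a\omega=\xi\gamma_a\qquad\text{for some }\ \xi:\CC^k\otimes\Sigma^-\to B .
\]
We call it \emph{unitary} if $\omega^*\omega=h\otimes1$, where $h$ is a function with values in the positive definite Hermitian $k\times k$ matrices.

\begin{lemma}\label{integr}
For a twistor spinor $\omega$, the two-form $F_B^+\circ\omega$ vanishes if and only if $\nabla^*\nabla\omega=\frac s{12}\omega$.
\end{lemma}

{\it Proof:} Decompose $F_B^+\circ\omega$ according to
$\Lambda^+\otimes S^+=\mathrm{Sym}^3S^+\oplus S^+$.
The tensor $\nabla_a\nabla_b\omega=(\nabla_a\xi)\gamma_b$ is an equivariant image of $\nabla\xi$, which has spinor type $S^+\otimes S^-\otimes S^-$. Hence it has no component of type $\mathrm{Sym}^3S^+$. Since $W^+=0$, the Ricci identity shows that $F_B^+\circ\omega$ has no such component either.

The other component is the term $F_B^+\cdot\omega$ in (\ref{lich}). We have $D^+\omega=4\xi$ and $D^-\xi=\nabla^*\nabla\omega$, so this term equals $3\nabla^*\nabla\omega-\frac s4\omega$. $\Box$

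We write $\Delta=d^*d$, and $\tr$ for the partial trace over $\Sigma^-$.

\begin{proposition}\label{local}
There is a natural bijection between the isomorphism classes of
\begin{itemize}
\item[(a)] pairs $(B,\omega)$ of an instanton $B$ and a unitary twistor spinor $\omega:\CC^k\otimes\Sigma^+\to B$;
\item[(b)] triples $(E,\psi,f)$ of an instanton $E$, a homomorphism $\psi:\CC^k\otimes\Sigma^-\to E$ and a positive definite Hermitian matrix function $f$, such that
\begin{equation}\label{osborn}
D^-\psi=0,\qquad \Delta f+\tfrac s6f=4\tr(\psi^*\psi).
\end{equation}
\end{itemize}
Here $E=\ker\omega^*$ with the projected connection, and $\omega^*\omega=f^{-1}\otimes1$.
\end{proposition}

{\it Proof:} We first disregard the conditions on the curvature and the equations (\ref{osborn}). Given $(B,\omega)$, put $E=\ker\omega^*$ and $f=h^{-1}$. Decompose
\[
\xi=\psi h+\omega\beta,
\]
where $\psi$ takes values in $E$ and $\beta:\CC^k\otimes\Sigma^-\to\CC^k\otimes\Sigma^+$. We denote covariant derivatives of $h$ by subscripts and write $h\beta=X_b\gamma_b^*$ with matrix functions $X_b$. Differentiating $\omega^*\omega=h$ gives
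\[
h_a=X_a+X_a^*+\sum_{b\ne a}(X_b-X_b^*)\gamma_b^*\gamma_a .
\]
For fixed $a$ the four maps $\gamma_b^*\gamma_a$ form a basis of $\End\Sigma^+$. So the last equation means $X_b=h_b/2$. Differentiating $\omega^*x=0$ for a section $x$ of $E$ determines the normal part of $\nabla^Bx$. Altogether
\begin{equation}\label{connB}
\nabla_a\omega=(\psi h+\omega\beta)\gamma_a,\qquad
\beta=\tfrac12fh_b\gamma_b^*,\qquad
\nabla^B_ax=\nabla^E_ax-\omega\gamma_a^*\psi^*x .
\end{equation}

Conversely, let $E$ with a unitary connection, $\psi$ and $f>0$ be arbitrary. Give $B=E\oplus(\CC^k\otimes\Sigma^+)$ the metric $1\oplus h$, where $h=f^{-1}$, and let $\omega$ be the inclusion of the second summand. The same computation shows that (\ref{connB}) defines a unitary connection on $B$ for which $\omega$ is a unitary twistor spinor. The two constructions are mutually inverse.

It remains to compare the equations. By (\ref{connB}),
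\[
\nabla_a\xi=(\nabla^E_a\psi)h-\omega\gamma_a^*\psi^*\psi h+\psi h_a
+(\psi h+\omega\beta)\gamma_a\beta+\omega\nabla_a\beta .
\]
Multiply by $\gamma_a$ on the right and sum. The left side becomes $-\nabla^*\nabla\omega$. By (\ref{cliff}) we have $\gamma_a\beta\gamma_a=-fh_b\gamma_b$, so the component in $E$ is $-(D^-\psi)h$. The coefficient of $\omega$ is
\[
-2\tr(\psi^*\psi)h-\tfrac12fh_afh_b\,\gamma_a^*\gamma_b
+\tfrac12fh_{aa}-\tfrac12fh_afh_b\,\gamma_b^*\gamma_a .
\]
Its last three terms add up to $\frac12fh_{aa}-fh_afh_a=\frac12(\Delta f)h$. Therefore
\[
\nabla^*\nabla\omega-\tfrac s{12}\omega
=(D^-\psi)h-\tfrac12\,\omega\bigl(\Delta f+\tfrac s6f-4\tr(\psi^*\psi)\bigr)h .
\]
By Lemma \ref{integr}, the equations (\ref{osborn}) are thus equivalent to $F_B^+\circ\omega=0$.

On the other hand, the Gauss equation is
\[
F^E_{ab}=\mathrm{pr}_E\,F^B_{ab}|_E+\psi h(\gamma_a\gamma_b^*-\gamma_b\gamma_a^*)\psi^* .
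\]
Its last term is anti-self-dual, because $\Lambda^+$ acts trivially on $\Sigma^-$. Since $F_B^+$ is skew-Hermitian, it vanishes exactly when $F_B^+\circ\omega=0$ and $F_E^+=0$. $\Box$

\subsection{The ADHM theorem}

On $P=\PP(\Sigma^+)$ let $\mathcal U\subset\pi^*\Sigma^+$ be the tautological line bundle and let $\mathcal L=\pi^*\ell\otimes\mathcal U^{-1}$ be the quotient. Both are holomorphic, of degrees $-1$ and $1$ on twistor fibres. For an instanton $B$, restriction to $\mathcal U$ identifies twistor spinors $\Sigma^+\to B$ with holomorphic maps $\mathcal U\to\pi^*B$ (see \cite{Hi}). The twistor equation is preserved by conjugation, so $\omega^*$ likewise gives a holomorphic map $\pi^*B\to\mathcal L$. Thus a twistor spinor $\omega:\CC^k\otimes\Sigma^+\to B$ yields maps
\begin{equation}\label{monad}
\mathcal U^{\oplus k}\stackrel{\omega}{\longrightarrow}\pi^*B
\stackrel{\omega^*}{\longrightarrow}\mathcal L^{\oplus k}.
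\end{equation}
Their composition vanishes exactly when $\omega^*\omega$ has the form $h\otimes1$. Hence (\ref{monad}) is a monad exactly when $\omega$ is unitary, and its cohomology is then the instanton bundle of $\ker\omega^*$. We call such a monad \emph{unitary}. Two of them are isomorphic if they differ by an isomorphism of the instantons $B$ and a constant matrix in $GL_k(\CC)$.

\begin{theorem}\label{adhm}
Taking cohomology gives a bijection between the isomorphism classes of
\begin{itemize}
\item[(a)] unitary monads (\ref{monad}) in which $B$ is a minimal instanton of rank $r+2k$ with $c_1(B)=c+ke$;
\item[(b)] instantons of rank $r$, first Chern class $c$ and charge $k$.
\end{itemize}
\end{theorem}

{\it Proof:} We apply Proposition \ref{local} on all of $M$. Since $s>0$, the operator $\Delta+s/6$ is invertible and has a strictly positive Green's function. So (\ref{osborn}) determines $f$ from $\psi$. For $v\in\CC^k$ put $\psi_v=\psi(v\otimes\cdot)\in K(E)$. Then
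\[
v^*fv=4(\Delta+s/6)^{-1}|\psi_v|^2 .
\]
Consequently $f$ is positive definite everywhere if and only if $v\mapsto\psi_v$ is injective. Thus the pairs $(B,\omega)$ correspond to instantons $E$ with an injection $\CC^k\to K(E)$.

Topologically $B=E\oplus(\Sigma^+)^{\oplus k}$. This gives the rank and first Chern class of $B$, and by (\ref{ksigma}) also
\[
k(B)=k(E)-k .
\]
So $B$ is minimal exactly when the injection is an isomorphism. Finally, replacing $\omega$ by $\omega g$ with $g\in GL_k(\CC)$ leaves $E$ unchanged and replaces $\psi$ by $\psi(g^*)^{-1}$. Dividing by $GL_k(\CC)$ therefore forgets the basis of $K(E)$. $\Box$

\medskip
{\it Remark.} For $n=0$ minimal instantons are flat, and we recover the theorem of \cite{ADHM}. An irreducible instanton has an orbit of framings of dimension $r^2-1$. For $n=1$, Lemma \ref{basic} therefore shows that minimal instantons are sums of copies of $\CC$ and $\ell$, and (\ref{monad}) consists of sums of line bundles (compare \cite{B1}). If $P$ contains a surface $S$ as in the introduction, then $\mathcal L=\mathcal O(S)$ and $\mathcal U=\mathcal O(-\bar S)$ for suitable signs of the $e_i$.

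\section{Moduli of framed instantons}

\subsection{The diagonal in rank two}

After twisting by a line bundle and renumbering the $e_i$, a bundle of rank two has $c_1=e_1+\dots+e_d$ with $0\le d\le n$. Its charge is then $c_2$. We fix $d$, denote the bundle with $c_2=k$ by $E_k$, and put
\[
\M_k=\M(2,e_1+\dots+e_d,k),\qquad m=\dim\M_k=8k+2d .
\]
Since $M$ is simply connected, we may fix the connection on the determinant. Let $\mathcal A_k$ be the affine space of unitary connections of Sobolev class $W^{1,3}$ with this determinant. Let $\mathcal G_k$ be the group of gauge transformations of class $W^{2,3}$ and determinant one; these are continuous. The quotient $\mathcal B_k$ of $\mathcal A_k$ by the transformations equal to $1$ at $p$ is a connected Banach manifold, and $\M_k$ is a closed submanifold.

\begin{lemma}\label{diag}
There is a real vector bundle $H$ of rank $m$ on $\M_k\times\M_k$ with a section $\sigma$ that vanishes exactly on the diagonal. The restriction of $\sigma$ to each $\M_k\times\{A'\}$ is transverse to zero.
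\end{lemma}

{\it Proof:} The bundle $\V=\RR\oplus\mathfrak{su}(E_k)\subset\End E_k$ consists of the real multiples of special unitary maps. For $A,A'\in\mathcal A_k$ the formula
\[
\nabla\phi=\nabla_A\circ\phi-\phi\circ\nabla_{A'}
\]
defines an orthogonal connection on it. We denote the result by $\V_{A,A'}$. If $A$ and $A'$ are instantons, it is a real instanton. Put
\[
H_{A,A'}=H^1_p(\V_{A,A'}),\qquad \sigma(A,A')=[\nabla\phi],
\]
where $\phi$ is any section with $\phi(p)=1$. Both are equivariant under pairs of based gauge transformations. The rank of $H$ is $m$ by (\ref{dim}).

The section vanishes exactly when there is a parallel $\phi$ with $\phi(p)=1$. Such a $\phi$ has constant length, so it is a based gauge transformation from $A'$ to $A$. Taking $\phi=1$ we see that $\sigma(A,A')=[A-A']$. The derivative in $A$ at $A=A'$ is therefore the natural map
\[
H^1_p(\mathfrak{su}(E_k))\longrightarrow H^1_p(\RR)\oplus H^1_p(\mathfrak{su}(E_k)).
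\]
It is an isomorphism because $H^1_p(\RR)=H^1(M,\RR)=0$. $\Box$

\begin{proposition}\label{mukai}
If $\M_k$ has a compact component $C$, then $\M_k=C$.
\end{proposition}

{\it Proof:} For $m=0$ the instantons are flat and $\M_k$ is a point. Let $m>0$. The operators $d^*\oplus d^+$ on $\Omega^1(\V_{A,A'})$, from $W^{1,3}$ to $L^3$, form a real Fredholm family over all of $\mathcal B_k\times\mathcal B_k$. Since $\mathcal B_k$ is connected, its index over $C\times\{A'\}$ is an element $\iota\in KO(C)$ independent of $A'$.

Let $A'\in\M_k$. Then $d^+$ is surjective, so $\iota$ is the index of the second map in
\[
\{\phi\in W^{2,3}(\V):\phi(p)=0\}\stackrel{d}{\longrightarrow}\ker d^+
\stackrel{d^*}{\longrightarrow}L^3(\V).
\]
The first map has index $-H$. On all of $W^{2,3}(\V)$ the family $d^*d$ is homotopic to the invertible family $d^*d+1$. Hence the composition has index $-\V_p$, and $\V_p$ is trivialized by the framings. We obtain
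\[
H|_{C\times\{A'\}}=\iota+4\qquad\text{in }KO(C).
\]
In particular the Stiefel--Whitney number $w_m(H|_{C\times\{A'\}})[C]$ does not depend on $A'\in\M_k$. By Lemma \ref{diag} it equals $1$ for $A'\in C$ and $0$ for $A'\notin C$. $\Box$

\subsection{Connectedness}

The noncompact components are treated by cutting and pasting. For this we need a version of Taubes' deformation of almost anti-self-dual connections \cite{T1}, \cite{T2}. Put
\[
\mathcal A_k^\eta=\{A\in\mathcal A_k:\|F_A^+\|_2<\eta\}.
\]

\begin{lemma}\label{retract}
There is an $\varepsilon>0$, depending only on the metric, such that for all $k$ and $0<\eta\le\varepsilon$ the set $\mathcal A_k^\eta$ has a $\mathcal G_k$-equivariant deformation retraction onto the set of instantons.
\end{lemma}

{\it Proof:} Let $L_A=d_A^+d_A^*$ on $\Omega^+(\mathfrak{su}(E_k))$. Then $2L_A$ differs from $\nabla_A^*\nabla_A+s/3$ by an algebraic term linear in $F_A^+$. By the inequalities of Kato and Sobolev there are $\varepsilon,c>0$ such that
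\[
\langle L_Au,u\rangle\ge c\bigl(\|\nabla_Au\|_2^2+\|u\|_2^2\bigr)
\qquad\text{for }A\in\mathcal A_k^\varepsilon .
\]
So $L_A:W^{2,3}\to L^3$ is invertible. Given $A_0\in\mathcal A_k^\eta$, put $\varphi=F^+_{A_0}$ and consider the ordinary differential equation
\[
\dot A_t=-d_{A_t}^*u_t,\qquad u_t=L_{A_t}^{-1}\varphi
\]
in $\mathcal A_k^\varepsilon$. Its solution satisfies $F^+_{A_t}=(1-t)\varphi$ and depends continuously and equivariantly on $A_0$. It suffices to show that it exists up to $t=1$. In what follows, constants may depend on $A_0$ but not on $t\le1$.

Coercivity bounds $\|u\|_2$ and $\|\nabla_{A_t}u\|_2$. By Kato's inequality $\Delta|u|\le C|\varphi|(1+|u|)$. As $\varphi\in L^3$, Moser iteration gives $\|u\|_\infty\le C$.

The form $a=d_{A_t}^*u$ satisfies $d_{A_t}^+a=\varphi$ and $|d_{A_t}^*a|\le C|\varphi||u|$. The norm $\|F_{A_t}\|_2$ is bounded by the Chern--Weil formula. So the Weitzenb\"ock formula for one-forms gives
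\[
\|\nabla_{A_t}a\|_2^2\le C(1+\|a\|_4^2).
\]
Integration by parts gives
\[
\|a\|_4^4=\int\bigl\langle d_{A_t}^+(|a|^2a),u\bigr\rangle\le C\|a\|_4^2\,\|\nabla_{A_t}a\|_2 .
\]
Together these imply $\|a\|_4\le C$. Writing $A_t=A^\circ+b$ with a fixed smooth connection $A^\circ$, we obtain $\|b\|_4\le C$.

Now we take derivatives and Sobolev norms with respect to $A^\circ$. The elliptic estimate for $L_{A^\circ}$ yields
\[
\|u\|_{W^{2,3}}+\|\dot b\|_{W^{1,3}}\le
C\bigl(1+\|b\|_{W^{1,3}}+\|b\|_6^2+\|b\|_6\|\nabla u\|_6\bigr).
\]
By the inequalities of H\"older, Sobolev and Gagliardo--Nirenberg,
\[
\|b\|_6^2\le\|b\|_4\|b\|_{12}\le C\|b\|_{W^{1,3}},\qquad
\|\nabla u\|_6^2\le C\|u\|_\infty\|u\|_{W^{2,3}} .
\]
Hence $\|\dot b\|_{W^{1,3}}\le C(1+\|b\|_{W^{1,3}})$. By Gronwall's lemma $\dot b$ is bounded in $W^{1,3}$, so the solution extends to $t=1$. $\Box$

In particular, the components of $\mathcal A_k^\eta/\mathcal G_k$ correspond bijectively to those of $\M_k/SU(2)$, and hence to those of $\M_k$.

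We shall use the theorem of Taubes \cite{T2} that on the round sphere $S^4$ the moduli space of $SU(2)$-instantons of each charge $l\ge1$ is path connected.

\begin{proposition}\label{ends}
Let $k\ge1$, and assume that $\M_j$ is nonempty and connected for $0\le j<k$. Then $\M_k$ is nonempty and has at most one noncompact component.
\end{proposition}

{\it Proof:} Choose $\varepsilon$ as in Lemma \ref{retract} for both $M$ and $S^4$, and put $\eta=\varepsilon/4$. Over a ball in $M$ we regard our connections as $SU(2)$-connections by removing a square root of the determinant. The word ``flat'' is meant in this sense.

A smooth connection can be made flat near a point by cutting off its connection form, in radial gauge, inside a ball of radius $\rho$. The curvature changes by $O(\rho^2)$ in $L^2$, uniformly in compact families. Nothing changes if the connection was already flat on that ball.

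Let $1\le l\le k$. Let $A\in\mathcal A_{k-l}^\eta$ be smooth and flat on a ball $B_\rho(x)$. Let $I$ be a smooth $SU(2)$-connection of charge $l$ on $\RR^4\cup\{\infty\}$ with $\|F_I^+\|_2<\eta$, flat outside $B_{\rho/2}(0)$. Using oriented normal coordinates at $x$ and an identification of the flat bundles, we insert $I$ into the ball and obtain a connection $A\#I$ on $E_k$. The metric on the ball is Euclidean up to $O(\rho^2)$, and $\|F_I\|_2$ is bounded in terms of $k$ and $\eta$. So there is a $\rho_0$ such that $A\#I\in\mathcal A_k^{3\eta}$ whenever $\rho\le\rho_0$. We then call $A\#I$ a \emph{graft of weight $l$}.

Flattening and dilating instantons produces grafts of every weight $1,\dots,k$. By Lemma \ref{retract}, $\M_k$ is nonempty.

\emph{All grafts lie in one component of $\mathcal A_k^\varepsilon/\mathcal G_k$.} Consider first two grafts $A_0\#I_0$ and $A_1\#I_1$ of the same weight. By the hypothesis, Taubes' theorem and Lemma \ref{retract}, there are paths $A_t$ and $I_t$ joining their constituents up to gauge, along which $\|F^+\|_2<\eta$. This condition is open, so we may take the paths smooth. We also join the centres, the frames and the identifications of fibres, all of which range over connected spaces. Flatten $A_t$ near its centre and $I_t$ near $\infty$, on sufficiently small balls, and then shrink all $I_t$ by a sufficiently strong dilation. This gives a path of grafts. Its ends are joined to the given grafts by the dilations.

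For $l\ge2$ take $I=I'\#I''$, where $I'$ and $I''$ have charges $l-1$ and $1$. If the self-dual curvatures of $A,I',I''$ and the radii are small enough, then $A\#I$ is also a graft of weight one, with background $A\#I'$. This links the different weights.

\emph{Every noncompact component of $\M_k$ lies in the component of the grafts.} By Uhlenbeck's theorem such a component contains a sequence $A_j$ whose curvature concentrates at a nonempty finite set. Away from this set the sequence converges smoothly, up to gauge, to an instanton defined on all of $M$. Let $x$ be a point of concentration and let $\rho$ be small.

For large $j$ there is a gauge on the annulus $\rho/4\le|y|\le2\rho$ around $x$ in which the connection form of $A_j$ is $O(\rho)$ and its derivative is $O(1)$. Deform this form linearly, with a cutoff function, until it vanishes on $\rho/2\le|y|\le\rho$. Along the deformation $\|F^+\|_2=O(\rho^2)$.

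The resulting connection has the form $A\#I$, where $A$ and $I$ arise by extending the outer and the inner part trivially. Both have $\|F^+\|_2=O(\rho^2)$. The charge $l$ of $I$ is positive by the Chern--Weil formula, because energy concentrates at $x$. Moreover $l\le k$, because by Lemma \ref{retract} the bundle of $A$ carries an instanton. So $A\#I$ is a graft. $\Box$

\begin{theorem}\label{conn}
For every $k\ge0$ the space $\M_k$ is a nonempty connected manifold of dimension $8k+2d$. In particular every moduli space of instantons of rank two on $M$ with fixed Chern classes, framed or unframed, is connected or empty.
\end{theorem}

{\it Proof:} By Lemma \ref{basic} the space $\M_0$ is nonempty and compact, so it is connected by Proposition \ref{mukai}. We continue by induction on $k$. If $\M_k$ has a compact component, we apply Proposition \ref{mukai}. Otherwise we apply Proposition \ref{ends}. $\Box$

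\medskip
{\it Remark.} Subsections 1.1, 2.1 and 2.2 use the curvature hypothesis only through $s>0$ and the positivity of the Weitzenb\"ock term $s/3-2W^+$ on $\Lambda^+$. The trace of this term is $s$. Theorem \ref{conn} therefore holds for every compact simply connected four-manifold with $s/3-2W^+>0$, that is, with half positive isotropic curvature.

\subsection{Tangent bundles and cohomology}

In \cite{Ma} the tangent spaces of the moduli problem are computed from a Koszul resolution of the twistor fibre $S\cap\bar S$. Without $S$, the fibre over $p$ is still the zero locus of a section of a bundle of rank two, which comes from the Green's function (compare Atiyah \cite{At}). Theorem \ref{conn} will allow us to deform this bundle to a sum of line bundles.

Let $G$ be the Green's function of $\Delta+s/6$ with pole $p$, and let $\rho$ be the distance from $p$.

\begin{lemma}\label{point}
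There is a minimal instanton $Q$ of rank two with determinant $\ell$, and a twistor spinor $\omega:\Sigma^+\to Q$, such that $G^{1/2}\omega$ is unitary of determinant one on $M\setminus\{p\}$.
\end{lemma}

{\it Proof:} Apply Proposition \ref{local} on $M\setminus\{p\}$ with $E=0$, $k=1$ and $f=G$. Identify the resulting instanton $Q$ with $\Sigma^+$ by $G^{1/2}\omega$. By (\ref{connB}) its connection is
\[
\nabla_a-\tfrac12\sum_{b\ne a}(\partial_b\log G)\,\gamma_b^*\gamma_a .
\]
The added term is trace-free, so $\det Q=\ell$ as a bundle with connection.

In normal coordinates $y$ we have $G=c\rho^{-2}+O(\rho^{-1})$, and this expansion may be differentiated twice. For the Euclidean metric and $G=c\rho^{-2}$ the construction gives the flat bundle, with $\omega=c^{-1/2}y_a\gamma_a$. Hence $F_Q=O(\rho^{-1})$. This is square integrable, so $Q$ extends over $p$. The section $\omega$ is $O(\rho)$ and solves the elliptic equation of Lemma \ref{integr}, so it extends smoothly.

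Its linear term at $p$ is $\xi(p)y_a\gamma_a$, and $\xi(p)$ is invertible because $\omega^*\omega=G^{-1}$. Thus $\omega$ has degree $\pm1$ on a small sphere around $p$, and $k(Q)=k(\Sigma^+)\pm1$. Since $k(Q)\ge0$, formula (\ref{ksigma}) gives $k(Q)=0$. $\Box$

\begin{proposition}\label{complex}
For every family of real instantons $\V$ parametrized by a manifold, $H^1_p(\V)$ and $K(\V\otimes\CC)$ are isomorphic as real vector bundles.
\end{proposition}

{\it Proof:} Let $Q'$ be an instanton of rank two with determinant $\ell$. The real multiples of unitary maps of determinant one form parallel real forms $R^\pm\subset\Hom(\Sigma^\pm,Q')$, compatible with Clifford multiplication. Let $K_{Q'}(\V)$ be the kernel of $D^-$ on $R^-\otimes\V$. By (\ref{lich}) the operator $D^+$ is injective, so these kernels form a vector bundle as $Q'$ and $\V$ vary.

For $Q'=\CC\oplus\ell$, projection to the first summand identifies $R^\pm$ with $\Hom(\Sigma^\pm,\CC)$. By Theorem \ref{conn} with $d=n$ and $k=0$, this $Q'$ is joined to $Q$ by a path of instantons. Hence
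\[
K_Q(\V)\cong K(\V\otimes\CC).
\]

For $\psi\in K_Q(\V)$ define a one-form with values in $\V$ by
\[
\alpha_a=\langle\psi\gamma_a,\omega\rangle ,
\]
using the inner product of $R^+$. Its derivative is
\[
\nabla_b\alpha_a=\langle(\nabla_b\psi)\gamma_a,\omega\rangle+\langle\psi\gamma_a,\xi\gamma_b\rangle .
\]
Since $D^-\psi=0$, the tensor $\nabla\psi$ has spinor type $S^+\otimes\mathrm{Sym}^2S^-$. So the first term has no trace and no component in $\Lambda^+$. The second term has type $S^-\otimes S^-$ and no component in $\Lambda^+$ either. Thus $d^+\alpha=0$. From $\xi=-\frac12(\partial_b\log G)\omega\gamma_b^*$ we also get
\[
\nabla_a\alpha_a=4\langle\psi,\xi\rangle=-2(\partial_a\log G)\alpha_a,
\]
that is, $d^*(G^2\alpha)=0$ away from $p$.

We claim that $\psi\mapsto[\alpha]\in H^1_p(\V)$ is injective. Suppose $\alpha=d\phi$ with $\phi(p)=0$. Then $\alpha=O(\rho)$ and $\phi=O(\rho^2)$. Integration by parts gives
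\[
\int_{M\setminus B_\rho(p)}G^2|\alpha|^2\le\int_{\partial B_\rho(p)}G^2|\phi||\alpha|=O(\rho^2).
\]
So $\alpha=0$. Away from $p$ the four sections $\omega\gamma_a^*$ span $R^-$, and therefore $\psi=0$. By (\ref{dim}) the ranks agree, so $K_Q(\V)\cong H^1_p(\V)$. $\Box$

Taking $\V=\mathfrak u(E)$ in Lemma \ref{basic}, we obtain a result in all ranks.

\begin{corollary}\label{ac}
Every framed moduli space $\M(r,c,k)$ has an almost complex structure whose complex tangent bundle is $K(\End E)$.
\end{corollary}

In rank two the proposition also turns Lemma \ref{diag} into an integral formula for the diagonal.

\begin{theorem}\label{ring}
The compact manifold $\M_0=\M(2,e_1+\dots+e_d,0)$ has the cohomology ring of $(\PP^1_\CC)^d$:
\[
H^*(\M_0,\ZZ)=\ZZ[x_1,\dots,x_d]/(x_1^2,\dots,x_d^2).
\]
Here $x_i$ is the first Chern class of the line bundle $\Lambda_i=K(E\otimes\ell_i)$.
\end{theorem}

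{\it Proof:} By (\ref{twist}), the bundle $K(E\otimes\ell_i)$ has rank one for $i\le d$ and vanishes for $i>d$. The manifold $\M_0$ is connected and oriented. The complexification of $\V_{A,A'}$ is $\Hom(E_{A'},E_A)$. By Lemma \ref{diag} and Proposition \ref{complex}, the class of the diagonal is therefore
\[
\delta=\pm c_d(W),\qquad W=K\bigl(\Hom(E_{A'},E_A)\bigr).
\]

Let $\mathcal E$ be the universal bundle on $\M_0\times M$. The group $K^0(M)$ is free with basis $1,\ell_1,\dots,\ell_n,[p]$, and $K^1(M)=0$. By Poincar\'e duality the pairing $(u,v)\mapsto k(uv)$ is perfect. Expand
\[
\mathcal E\in K^0(\M_0\times M)=K^0(\M_0)\otimes K^0(M)
\]
in the dual basis. By the index theorem for families, the coefficients are $K(E)=0$, the bundles $K(E\otimes\ell_i)$, and up to sign the trivial bundle $\mathcal E|_{\M_0\times\{p\}}$. Put $\Lambda_0=\CC$. The same theorem now shows that $W$ is an integral combination of the classes $\Lambda_i\boxtimes\Lambda_j^*$ with $0\le i,j\le d$. So $\delta$ is a polynomial in the classes $x_i\times1$ and $1\times x_j$. Every $y\in H^*(\M_0,\ZZ)$ satisfies
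\[
y=\mathrm{pr}_{1*}(\delta\cup\mathrm{pr}_2^*y),
\]
and hence is a polynomial in the $x_i$.

In $K^0(M)$ we have $\ell_i+\ell_i^{-1}-2=-[p]$. For $i\le d$ it follows that the sum of the two line bundles $\Lambda_i$ and $K(E\otimes\ell_i^{-1})$ is stably trivial. This gives $x_i^2=0$. Thus the square-free monomials span the cohomology, and $x_1\cdots x_d$ generates $H^{2d}(\M_0,\ZZ)=\ZZ$. Multiplying by complementary monomials shows that they are linearly independent. $\Box$

\end{document}
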